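\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\og}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Inelastic collisions of Gaussons]{Inelastic collisions of Gaussons for the logarithmic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study collisions of Gaussons, the solitary waves of the focusing logarithmic Schr\"odinger equation (LogSE), in one space dimension. We prove that the collision of two Gaussons with different amplitudes is inelastic at every relative speed: the incoming two-Gausson solution does not converge in the energy space to any sum of Gaussons as $t\to+\infty$. Moreover, the mass that it carries ahead of all the Gaussons is larger than any negative power of $t$. The same conclusions hold for $N$ Gaussons with generic parameters. The radiation comes from the zeros created by the interference of the Gaussian tails. At each zero, the singularity of the logarithm emits waves of arbitrarily high speed, and a monotonicity formula shows that these waves escape.
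\end{abstract}

\section{Introduction}
This paper is devoted to the logarithmic Schr\"odinger equation (LogSE) of Bia{\l}ynicki-Birula and Mycielski \cite{BiMy76}, posed on the line,
\begin{equation}\label{LSE}
i\p_tu+\p_{xx}u=\lambda u\ln|u|^2,\qquad x\in\R,\quad t\in\R .
\end{equation}
We refer to \cite{CaGa} for the case $\lambda>0$, and to \cite{Ca22} for a survey. Here we deal with the focusing case $\lambda<0$. After rescaling $t$ and $x$ we may take $\lambda=-1$, and we write $f(z)=z\ln|z|^2$. The Cauchy problem is globally well posed in the energy space $W=\{u\in H^1(\R):|u|^2\ln|u|^2\in L^1(\R)\}$. Solutions are bounded in $H^1$ uniformly in time, and they conserve the \emph{mass} and the \emph{energy}
\[
M(u)=\int|u|^2dx,\qquad E(u)=\int\big(|u_x|^2-|u|^2\ln|u|^2\big)dx,
\]
see \cite{CaHa,Caz,HaOz}. The solitary waves are the \emph{Gaussons} \cite{BiMy79}
\begin{equation}\label{Gaus}
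G_j(t,x)=\exp\Big(\frac{1+\og_j}{2}-\frac{(x-x_j-2v_jt)^2}{2}+i\big(v_jx+(\og_j-v_j^2)t+\theta_j\big)\Big),
\end{equation}
with real parameters $\og_j,v_j,x_j,\theta_j$. The amplitude is $e^{(1+\og_j)/2}$, the velocity is $2v_j$, and
\begin{equation}\label{ME}
M(G_j)=\sqrt\pi\,e^{1+\og_j},\qquad E(G_j)=(v_j^2-\og_j)M(G_j).
\end{equation}
Gaussons are orbitally stable \cite{Caz,Ar}. Ferriere proved a superposition principle for distant Gaussons \cite{Fe20}, and constructed solutions which behave like a prescribed sum of Gaussons in one direction of time \cite{Fe21}; see also \cite{Be}. These results describe Gaussons as long as they are far from each other.
\smallbreak

What happens when they collide has been studied numerically, starting with \cite{OB}. Bao, Carles, Su and Tang \cite[Example~3]{BCST} simulated collisions over long times, for equal and for different amplitudes. They observed the emission of small waves in slow collisions, while fast collisions resembled those of the cubic Schr\"odinger equation. They asked to what extent the dynamics of the two equations are alike. For the cubic equation, which is integrable, every collision is \emph{elastic}: the solitons emerge with their amplitudes and velocities, and nothing else is produced \cite{ZS}.

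For non-integrable equations collisions are expected to be inelastic, but proofs are rare. Martel and Merle established inelasticity for the quartic Korteweg--de Vries equation, for very different or nearly equal solitons \cite{MM11a,MM11b} and under explicit conditions on the speeds \cite{MM15}. They also treated the energy critical wave equation in dimension five \cite{MM18}. For Schr\"odinger equations, collisions have been described in perturbative regimes, such as large relative speed \cite{AFS} or a small soliton meeting a large one \cite{Pe}. We know of no rigorous result on the outcome of a collision of Gaussons.
\smallbreak

The purpose of this paper is to prove that \emph{the collision of two Gaussons with different amplitudes is always inelastic}. There is no condition on the relative speed, on the phases, or on the ratio of the amplitudes, and no rate of convergence is assumed at $t=+\infty$. We also obtain a lower bound on the radiation: the incoming solution $U$ satisfies, for every $\kappa>0$ and all large $t$,
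\begin{equation}\label{intro}
\|U(t)\|_{L^2(x\ge t\ln t)}\ge\exp\big(-(\ln t)^\kappa\big).
\end{equation}

We never describe the collision itself. Following the strategy of \cite{MM15,MM18}, we find a tail that is created long before the collision and survives it. The origin of this tail is specific to the logarithm. Gaussons with different amplitudes have different frequencies, so the interference of their tails creates a sequence of zeros, isolated in space-time, at times $t_n\to-\infty$. It is known that zeros limit the regularity of solutions when the nonlinearity is not smooth \cite{CDW}. Here the Fourier transform of $f(U)$ near a zero decays only algebraically along the characteristic parabola, so each zero emits waves of arbitrarily high speed. The main difficulty is that we have no control on the other zeros of $U$, far in the tails, where these waves could be absorbed. We overcome it by working in a very short window of time after $t_n$, during which only the fastest waves leave the interaction region.

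The paper is arranged as follows. In Section~\ref{sec:main} we state the results and locate the zeros. In Section~\ref{sec:model} we introduce a regularized model for the solution near one zero and study its regularity. In Section~\ref{sec:rad} we estimate the emitted waves and prove \eqref{intro}. In Section~\ref{sec:long} we show that \eqref{intro} is incompatible with convergence to a sum of Gaussons. We write $\|\cdot\|$ for the norm of $L^2(\R)$. The positive constants $c$ and $C$ may depend on the parameters of the Gaussons and on the number of derivatives taken.

\section{Collisions of Gaussons}\label{sec:main}

\subsection{Main results}
Let $G_1,\dots,G_N$ be $N\ge2$ Gaussons with distinct velocities, and set $G=\sum_jG_j$. By \cite{Fe21} and time reversal, there is a unique solution $U\in C(\R;W)$, with $xU\in L^\infty_{\rm loc}(\R;L^2)$, such that
\begin{equation}\label{inc}
\|U(t)-G(t)\|_{H^1}+\|x(U(t)-G(t))\|=O(e^{-ct^2})\quad\text{as }t\to-\infty
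\end{equation}
for some $c>0$. We call $U$ the \emph{incoming multi-Gausson}. Its energy is $E(U)=\sum_jE(G_j)$. We assume:
\begin{itemize}
\item[(H)] $\min_{j\ne k}|v_j-v_k|$ is attained by a single pair $\{j,k\}$, and $\og_j\ne\og_k$ for this pair.
\end{itemize}
For $N=2$ this only says that the amplitudes are different. For every $N$, it holds on an open set of parameters of full measure.

\begin{theorem}[Inelasticity]\label{thm1}
Assume {\rm(H)}. There is no finite family of Gaussons $G_j^+$ with distinct velocities such that
\begin{equation}\label{out}
\lim_{t\to+\infty}\Big\|U(t)-\sum_jG_j^+(t)\Big\|=0\qquad\text{and}\qquad\sum_jE(G_j^+)=E(U).
\end{equation}
\end{theorem}

\begin{remark}
Both conditions in \eqref{out} hold if $U-\sum_jG_j^+\to0$ in the energy space. If the $G_j^+$ have the same amplitudes and velocities as the $G_j$, the second condition is automatic by \eqref{ME}. Hence an elastic collision is impossible even in the $L^2$ sense.
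\end{remark}

\begin{theorem}[Radiation]\label{thm2}
Assume {\rm(H)} and let $\kappa>0$. There exists $K_0$ such that, for all $K\ge K_0$ and $0\le t\le e^K$, and for both signs,
\[
\|U(t)\|_{L^2(\pm x\ge K(1+t))}\ge\exp(-K^\kappa).
\]
\end{theorem}

\begin{remark}
The choice $K=\ln t$ gives \eqref{intro}. The choice $t=0$ shows that $U(0)$, although built from Gaussians, does not decay exponentially in space, nor like $\exp(-|x|^\kappa)$ for any $\kappa>0$. The multi-solitons of the cubic equation do decay exponentially.
\end{remark}

\begin{remark}
Multiplying $U(t,x_1)$ by a static Gausson in the other variables gives a solution in $\R^d$, so Theorem~\ref{thm2} extends to head-on collisions in any dimension. The proof does not cover two Gaussons of equal amplitude, nor collisions with a nonzero impact parameter. In those cases the sum of the Gaussons does not have zeros of the type used below.
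\end{remark}

\subsection{Zeros of the sum of two Gaussons}
We first collect three properties of $f$. The inequality $|\im((f(a)-f(b))(\bar a-\bar b))|\le2|a-b|^2$ of \cite{CaHa} implies that, if $i\tilde u_t+\tilde u_{xx}+f(\tilde u)=\mathcal R$, then for $t\ge t_0$
\begin{equation}\label{stab}
\|(U-\tilde u)(t)\|\le e^{2(t-t_0)}\|(U-\tilde u)(t_0)\|+\int_{t_0}^te^{2(t-t')}\|\mathcal R(t')\|dt'.
\end{equation}
The identity $f(a+b)-f(a)-f(b)=a\,(f(1+b/a)-f(b/a))$ gives
\begin{equation}\label{f1}
|f(a+b)-f(a)-f(b)|\le C|a|^{1/4}|b|^{3/4}\quad\text{for }|b|\le|a|.
\end{equation}
Finally, for $a,b$ in a bounded set,
\begin{equation}\label{f2}
|f(a+b)-f(a)|\le C|b|\big(1+\big|\ln|b|\big|\big).
\end{equation}

The equation is invariant under translations, Galilean transformations, and the maps $u\mapsto ke^{it\ln|k|^2}u$, $k\in\mathbb C\setminus\{0\}$. Using these symmetries, we may assume that the pair in (H) is
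\begin{equation}\label{Gpm}
G_\pm=\exp\Big(\frac12-\frac{x^2}2-2v^2t^2-iv^2t\pm\Theta\Big),\qquad
\Theta=2vtx+\frac\og2+i(vx+\og t+\theta),
\end{equation}
with $v>0$ and $\og\ne0$. Every other Gausson has $|v_j|>3v$. For $t\le0$ we have $\||G_+G_-|^{1/2}\|\le Ce^{-2v^2t^2}$, and $\||G_jG_k|^{1/2}\|\le Ce^{-(2+c)v^2t^2}$ for all the other pairs. By \eqref{f1}, $|f(G)-\sum_jf(G_j)|\le C\sum_{j<k}|G_jG_k|^{1/2}$. Letting $t_0\to-\infty$ in \eqref{stab}, we obtain
\begin{equation}\label{L2}
\|U(t)-G(t)\|\le Ce^{-2v^2t^2},\qquad t\le0.
\end{equation}

The function $G_++G_-$ vanishes exactly where $\cosh\Theta=0$. For $t<0$, its zeros are the points $(t_n,\bar x_n)$ given by
\[
\bar x_n=-\frac{\og}{4vt_n},\qquad \og\Big(t_n-\frac1{4t_n}\Big)+\theta\in\frac\pi2+\pi\mathbb Z.
\]
Since $\og\neq0$, they form a sequence with $t_n\to-\infty$ and $t_n-t_{n+1}\to\pi/|\og|$.

\section{A regularized model near a zero}\label{sec:model}
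In this section we construct an approximation of $U-G$ near $(t_n,\bar x_n)$, for large $n$. Set
\[
\ell=2v|t_n|,\qquad\gamma=2v\ell,\qquad\delta=\ell^{-1/10},\qquad\ep=e^{-\ell\delta},\qquad t=t_n+s,\qquad x=\bar x_n+y.
\]
Constants do not depend on $n$. A quantity is called \emph{negligible} if it is $O(\ell^{-k})$ for every $k$.

\subsection{The model}
By \eqref{Gpm} we have $G_\pm=\alpha g_\pm$, where
\[
\alpha(s)=c_ne^{-\ell^2/2+\gamma s},\qquad g_\pm=\pm\tfrac12e^{q\pm\vartheta},\qquad g:=g_++g_-=e^q\sinh\vartheta .
\]
Here $c_n$ is a constant with $c\le|c_n|\le C$, and
\[
q=-\bar x_ny-\tfrac12y^2-2v^2s^2-iv^2s,\qquad\vartheta=-\ell y+i\og s+ivy+2v(\bar x_n+y)s .
\]
Note that $\bar x_n=O(\ell^{-1})$, and that $\ln|\alpha|^2=-\ell^2+m(s)$ with $m(s)=2\gamma s+\ln|c_n|^2$.

We fix a small $c_1>0$ such that, on the rectangle $Q_1=\{|s|\le\delta,\ \ell|y|\le c_1\}$, the differential of $g$ with respect to $(s,\ell y)$ is within $\frac14\min(1,|\og|)$ of the isomorphism
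\begin{equation}\label{iso}
\R^2\ni(s,Y)\mapsto i\og s-Y\in\mathbb C.
\end{equation}
On $Q=\{|s|\le\delta,\ |y|\le\delta\}$, we have $|\re\vartheta|\ge\ell|y|/2$ and $|g|\ge c_1/8$ as soon as $\ell|y|\ge c_1/2$. Put $c_0=c_1/16$.

Let $\chi\in C_c^\infty((-1,1);[0,1])$ be equal to $1$ on $[-\frac12,\frac12]$, and set
\[
\zeta=\chi(s/\delta)\chi(y/\delta),\qquad\beta=\chi(\ell y/c_1).
\]
In the spirit of \cite{BCST,CaGa}, we regularize the logarithm by $f_\ep(z)=z\ln(\ep^2+|z|^2)$. For bounded $z$,
\begin{equation}\label{fep}
|f_\ep-f|\le\ep,\qquad|Df_\ep|\le C\ell\delta,\qquad|D^kf_\ep(z)|\le C|z|^{1-k}\quad(k\ge2),
\end{equation}
where $D$ is the real differential. For $|z|\le c_0$ define
\[
\cN(s,y,z)=\zeta\big(\cN_0+\beta f_\ep(g+z)\big),\qquad
\cN_0=m(s)z+(1-\beta)f(g+z)-f(g_+)-f(g_-).
\]
The function $\cN$ is smooth. The model is
\begin{equation}\label{model}
iz_s+z_{yy}+(i\gamma-\ell^2)z+\Phi=0,\qquad\Phi=\cN(s,y,z),\qquad z=0\ \text{ for }s\le-\delta .
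\end{equation}

\begin{lemma}\label{lemN}
For $(s,y)\in Q$ and $|z|\le c_0$, we have $|\p_s^jD_z^k\cN_0|\le C\ell$ for all $j,k\ge0$, and $|D_z\cN|\le C\ell\delta$. Moreover, $\cN(s,y,0)$ is negligible for $|y|\ge\delta/4$.
\end{lemma}

\begin{proof}
On $Q$, the $s$-derivatives of $q$ and $\vartheta$ are bounded, $|m|\le C\ell\delta$ and $m'=2\gamma$. Let $C_1$ be a large constant. If $\ell|y|\le C_1$, then $|g_\pm|$, and $|g+z|$ on the support of $1-\beta$, are bounded above and below. So all the $(s,z)$-derivatives of $\cN_0-mz$ are bounded there.

If $\ell|y|\ge C_1$, then $\beta=0$, and one of $g_\pm$, say $g_+$, satisfies $|g_+|\ge4(|g_-|+c_0)$. With $\tilde z=g_-+z$,
\[
f(g_++\tilde z)-f(g_+)=\tilde z\ln|g_+|^2+g_+f(1+\tilde z/g_+).
\]
Since $f$ is smooth near $1$ and $f(1)=0$, the last term has bounded $(s,z)$-derivatives. So has $f(g_-)$, while $\ln|g_+|^2$ is $O(\ell\delta)$ with bounded $s$-derivatives. Together with \eqref{fep}, this gives the two bounds. The last claim follows from \eqref{f1}, which gives $|\cN(s,y,0)|\le Ce^{-|\re\vartheta|/2}$ where $\beta=0$.
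\end{proof}

\subsection{Regularity estimates}
Suppose that $Z$ vanishes for $s$ sufficiently negative, and that
\[
iZ_s+Z_{yy}+(i\gamma-\ell^2)Z+\mathsf kZ+R=0,\qquad|\mathsf kZ|\le C\ell\delta|Z|.
\]
Since $\ell\delta\ll\gamma\ll\ell^2$, the $L^2$ energy estimate and the ellipticity of $\p_{yy}-\ell^2$ give
\begin{gather}
\|Z(s)\|\le\int_{-\infty}^se^{-\gamma(s-s')/2}\|R(s')\|ds',\label{en}\\
\ell^2\|Z\|+\|Z_{yy}\|+\ell^{3/2}\|Z\|_{L^\infty}+\ell^{1/2}\|Z_y\|_{L^\infty}\le C(\|Z_s\|+\|R\|).\label{ell}
\end{gather}
We apply this to $Z=\p_s^kz$ and $R=R_k$, where $R_0=\cN(s,y,0)$ and
\[
R_k=\p_s^k\Phi-D_z\cN\,\p_s^kz,\qquad k\ge1 .
\]
We write $V=g+z$ and $\Lambda=\ell/\delta$.

\begin{lemma}[Nondegenerate zero]\label{lemzero}
For large $n$, \eqref{model} has a smooth solution for $s\le\delta$, and
\begin{equation}\label{zb}
\|z\|_{L^\infty}+\ell^{-1}\|z_y\|_{L^\infty}+\|z_s\|_{L^\infty}\le C\ell^{-2/5},\qquad
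\|z_{ss}\|\le C\delta^{-2},\qquad\|z\|_{H^2}+\|z_s\|_{H^2}\le C\ell^2 .
\end{equation}
The function $V$ has a zero $(s_*,y_*)$ with $|s_*|+\ell|y_*|\le C\ell^{-2/5}$, and
\begin{equation}\label{nondeg}
|V|\ge c\,(|s-s_*|+\ell|y-y_*|)\quad\text{on }Q_1 .
\end{equation}
\end{lemma}

\begin{proof}
By the standard local theory, a smooth solution exists as long as $\|z\|_{L^\infty}<c_0$. We work on an interval $[-\delta,s_1]$ on which, in addition, $\|z_s\|_{L^\infty}\le\ell^{-1/4}$. Lemma~\ref{lemN} and \eqref{fep} give $\|R_0\|\le C\ell$ and $\|R_1\|\le C\Lambda$. Hence $\|z_s\|\le C\delta^{-1}$ by \eqref{en}, and $\|z\|_{L^\infty}+\ell^{-1}\|z_y\|_{L^\infty}\le C\ell^{-1/2}$ by \eqref{ell}.

It follows that, on $Q_1\cap\{s\le s_1\}$, the differential of $V$ with respect to $(s,\ell y)$ is within $\frac12\min(1,|\og|)$ of \eqref{iso}. So $V$ is bi-Lipschitz in these variables. If $(s',y')$ minimizes $|V|$ on this rectangle, then
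\[
|V(s,y)|\ge\tfrac12|V(s,y)-V(s',y')|\ge c\,(|s-s'|+\ell|y-y'|).
\]
Now $|R_2|\le C\ell\delta^{-2}+C\beta/|V|$ on $Q$, so $\|R_2\|\le C\ell\delta^{-2}+C|s-s'|^{-1/2}$. This singularity is integrable, and \eqref{en} gives $\|z_{ss}\|\le C\delta^{-2}$. Then \eqref{ell} yields $\|z_s\|_{L^\infty}\le C\ell^{-3/2}\Lambda=C\ell^{-2/5}$, as well as the $H^2$ bounds. The assumed bounds are thus improved, and by continuity \eqref{zb} holds up to $s=\delta$.

Finally, $V(0,0)=z(0,0)=O(\ell^{-2/5})$ and $\ell^{-2/5}\ll\delta$. The contraction principle provides the zero, and \eqref{nondeg} is the bi-Lipschitz property.
\end{proof}

\begin{lemma}[Regularity before the zero]\label{lembefore}
For all $k\ge0$ and $s<s_*$, we have $\|\p_s^k\Phi(s)\|\le C\ell^2(s_*-s)^{-k}$.
\end{lemma}

\begin{proof}
The case $k=0$ is clear. Let $\Delta=s_*-s$. We may assume $\Delta\le2\delta$, and we have $|V|\ge c\Delta$ on $Q_1$. We prove by induction that
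\begin{equation}\label{ind}
\|R_k\|\le C\Lambda\Delta^{1-k},\qquad k\ge1 .
\end{equation}
This holds for $k=1,2$ by the previous proof. Assume it up to the order $k\ge2$. In \eqref{en} we may integrate either the exponential or the power of $\Delta$. Together with \eqref{zb}, this gives
\begin{equation}\label{ind2}
\|\p_s^jz\|\le C\delta^{-1}\Delta^{1-j}\quad(1\le j\le k),\qquad
\|\p_s^jz\|\le C\Lambda\Delta^{2-j}\quad(2\le j\le k).
\end{equation}
Since $\ell^{-3/2}\Lambda\le1$, \eqref{ell} then gives $\|\p_s^jz\|_{L^\infty}\le C\Delta^{1-j}$ for $1\le j\le k-1$.

By the chain rule, $R_{k+1}$ is a sum of terms
\[
\p_s^aD_z^b\cN\,(\p_s^{j_1}z,\dots,\p_s^{j_b}z),\qquad a+j_1+\dots+j_b=k+1,\quad1\le j_i\le k .
\]
Lemma~\ref{lemN} and \eqref{fep} give $|\p_s^aD_z^b\cN|\le C\Lambda\Delta^{1-a-b}$. If all $j_i\le k-1$, the term is therefore $O(\Lambda\Delta^{-k})$, and it is supported in $|y|\le\delta$. If some $j_i$ equals $k$, then $a+b=2$, and the coefficient is $O(\Lambda+\Delta^{-1})$. The $L^2$ norm of the term is then at most $C(\Lambda+\Delta^{-1})\delta^{-1}\Delta^{1-k}\le C\Lambda\Delta^{-k}$. This proves \eqref{ind}. The lemma follows from \eqref{ind}, \eqref{ind2} and $|D_z\cN|\le C\ell\delta$.
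\end{proof}

Across the zero, $\Phi$ has only limited regularity, uniformly in $\ep$. To measure it, we fix $A\ge10$ and set
\[
\tau=\ell^{-A},\qquad h=\tau^{19/10},\qquad\text{so that}\quad\tau^2\le h\le\tau .
\]
We write $X\preceq Y$ if $X\le C\ell^{C'}Y$ for large $\ell$, where the exponent $C'$ is an absolute constant. In particular $C'$ is \emph{independent of $A$}, and $\ln(1/h)\preceq1$. For an interval $I$, let
\[
[\Psi]_I=\sup_{|\eta|\le h}\|\Psi(\cdot+\eta)-\Psi\|_{L^1(I;L^2)}.
\]
Let $V_0=(s-s_*)V_s(s_*,y_*)+(y-y_*)V_y(s_*,y_*)$ be the linearization of $V$ at its zero. It also satisfies \eqref{nondeg}. Set $\Phi_0=\beta f_\ep(V_0)$.

\begin{lemma}[Regularity across the zero]\label{lemacross}
For $I=[s_*-2\tau,s_*+2\tau]$,
\[
[\p_s^2\Phi]_I\preceq h^{1/2},\qquad[\p_s^2(\Phi-\Phi_0)]_I\preceq h .
\]
\end{lemma}

\begin{proof}
Write $\varrho=|s-s_*|+|y-y_*|$ and $J=(-\infty,\delta/2]$. For $|\eta|\le h$, write $\Delta_\eta\Psi=\Psi(\cdot+\eta)-\Psi$. By \eqref{zb}, $\|\Delta_\eta z_s\|\preceq|\eta|$ and $\|z_s\|_{H^2}\preceq1$, for any shift $\eta$. Interpolation gives $\|\Delta_\eta z_s\|_{L^\infty}\preceq|\eta|^{3/4}$. Using also $H^2\subset C^{1,1/2}$, we obtain on $Q_1$
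\begin{equation}\label{tay}
|\Delta_\eta V_s|\preceq h^{3/4},\qquad|V_s-\p_sV_0|\preceq\varrho^{3/4},\qquad|V-V_0|\preceq\varrho^{3/2}.
\end{equation}
We decompose
\[
\p_s^2\Phi=D_z\cN\,z_{ss}+P+H,\qquad H=\zeta\beta\,D^2f_\ep(V)(V_s,V_s),
\]
where $P$ is a polynomial of degree at most two in $z_s$. Let $\mathsf k$ be a coefficient of $P$, or $D_z\cN$, evaluated along the solution. It involves $f_\ep$ only through $f_\ep(V)$ and $Df_\ep(V)$. Hence $|\mathsf k|\preceq1$ and $|\p_s\mathsf k|\preceq|s-s_*|^{-1}$, so that $\|\Delta_\eta\mathsf k\|_{L^1(J;L^\infty)}\preceq h$. In particular $[P]_J\preceq h$.

Next, $|H|\preceq\varrho^{-1}$, and $|\Delta_\eta H|\preceq h\varrho^{-2}+h^{3/4}\varrho^{-1}$ for $|s-s_*|\ge2h$. Since $\|\varrho^{-a}\|_{L^2_y}\le C|s-s_*|^{1/2-a}$ for $a\geq1$, we get $[H]_J\preceq h^{1/2}$. We now apply \eqref{en} to $Z=\Delta_\eta z_{ss}$, with $R=(\Delta_\eta D_z\cN)\,z_{ss}(\cdot+\eta)+\Delta_\eta(P+H)$. This gives $\|\Delta_\eta z_{ss}\|\preceq h^{1/2}$ on $J$. Therefore
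\[
[D_z\cN\,z_{ss}]_I\preceq\tau h^{1/2}+h\preceq h ,
\]
and the first estimate follows.

It remains to bound $[H-H_0]_I$, where $H_0=\p_s^2\Phi_0$. We have $\zeta\beta=\beta$ for $|s-s_*|\le3\tau$. As $|V|$ and $|V_0|$ are at least $c\varrho$, \eqref{fep} and \eqref{tay} give $|D^kf_\ep(V)-D^kf_\ep(V_0)|\preceq\varrho^{3/2-k}$ for $k=2,3$. Hence $|H-H_0|\preceq\varrho^{-1/2}$, and
\[
|\Delta_\eta(H-H_0)|\preceq h\varrho^{-3/2}+h^{3/4}\varrho^{-1}\quad\text{for }|s-s_*|\ge2h .
\]
Integrating, we find $[H-H_0]_I\preceq h\ln(1/h)+h^{3/4}\tau^{1/2}\preceq h$.
\end{proof}

\section{Radiation estimates}\label{sec:rad}

\subsection{Emission of fast waves}
We keep the notation of Section~\ref{sec:model}, and set $p=\ell^3$, $t_*=t_n+s_*$ and $\alpha_*=|\alpha(s_*)|$. Note that $\alpha_*=e^{-\ell^2/2+o(\ell)}$.

\begin{proposition}\label{propem}
There exists $A_0$ such that, for every $A\ge A_0$ and all large $n$,
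\[
\alpha_*^{-1}\|U(t_*)\|_{L^2(x\ge p)}\ \text{ is negligible},\qquad
\alpha_*^{-1}\|U(t_*+\tau)\|_{L^2(x\ge3p)}\ge\tau^6 .
\]
\end{proposition}

The proof relies on three lemmas. We have $z=\cD\Phi$, where
\begin{equation}\label{Duh}
\cD\Psi(s,y)=i\int_0^\infty\!\!\int_\R\frac{e^{i\psi-\gamma r}}{\sqrt{4\pi ir}}\,\Psi(s-r,y')\,dy'dr,\qquad\psi=\frac{(y-y')^2}{4r}-\ell^2r .
\end{equation}

\begin{lemma}[Non-stationary phase]\label{lemnsp}
Let $|s|\le\delta$ and $0<y_0\le1$, and let $\Psi(s',y')$ be supported in $\{s'\ge-1,\ |y'|\le y_0\}$. Assume that one of the following holds for all $j\ge0$ and $s'<s$:
\begin{itemize}
\item[(i)] $\|\p_s^j\Psi(s')\|\le C\ell^2(s-s')^{-j}$;
\item[(ii)] $\|\p_s^j\Psi(s')\|\le C\ell^2h^{-j}$, and $\Psi(s')=0$ for $s'\le s-3\tau$.
\end{itemize}
Then $\|\cD\Psi(s)\|_{L^2(|y|\ge y_0+\delta^2)}$ is negligible.
\end{lemma}

\begin{proof}
Let $L=-r\p_r\psi=(y-y')^2/(4r)+\ell^2r$. Then $e^{i\psi}=iL^{-1}r\p_re^{i\psi}$ and $|(r\p_r)^jL|\le L$. Integrating by parts $k$ times in $r$, we get
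\[
|\cD\Psi(s,y)|\le C\sum_{j\le k}\iint L^{-k}r^{j-1/2}|\p_s^j\Psi(s-r,y')|\,dy'dr .
\]
Let $d=|y|-y_0\ge\delta^2$. In case (i) we use $L\ge\ell d$, which gives the bound $C\ell^2(\ell d)^{-k}$. In case (ii) we use $L\ge d^2/(12\tau)$, which gives $C\ell^2(\tau^2/(hd^2))^k$. Since $\ell\delta^2=\ell^{4/5}$ and $\tau^2/(h\delta^4)\le\ell^{-3/5}$, the result follows.
\end{proof}

Let $\chi_\tau(s)=\chi((s-s_*)/(2\tau))$.

\begin{lemma}[Exterior bounds]\label{lemext}
The quantity $\sup_{s\le s_*}\|z(s)\|_{L^2(|y|\ge\delta/2)}$ is negligible, and
\begin{gather}
\sup_{s\le s_*+\tau}\|z(s)\|_{L^2(|y|\ge\delta/2)}\preceq h^{5/2},\label{ext1}\\
\big\|(z-\cD[\chi_\tau\Phi_0])(s_*+\tau)\big\|_{L^2(|y|\ge1)}\preceq h^3 .\label{ext2}
\end{gather}
\end{lemma}

\begin{proof}
For $\delta/4\le y_0\le\delta$, define the truncated source and the exterior norm
\[
\Psi^{y_0}=\mathbf 1_{|y|\le y_0}\Psi,\qquad|||\cdot|||=\|\cdot\|_{L^2(|y|\ge y_0+\delta^2)}.
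\]
By Lemma~\ref{lembefore} and Lemma~\ref{lemnsp}(i), $|||\cD\Phi^{y_0}(s)|||$ is negligible for $s\le s_*$. For the same reason, $|||\cD[(1-\chi_\tau)\Phi^{y_0}](s)|||$ is negligible for $s_*\le s\le s_*+\tau$. Indeed, only the times $s'\le s_*-\tau$ contribute, and for those $s-s'\le2(s_*-s')$.

Let $\mu\in C_c^\infty(-1,1)$ have integral one and vanishing first and second moments, and put $\mu_h=h^{-1}\mu(\cdot/h)$. Let $\Psi$ be $\Phi$ or $\Phi-\Phi_0$, and convolve in $s$. The function $\chi_\tau(\mu_h*\Psi^{y_0})$ satisfies Lemma~\ref{lemnsp}(ii). By Taylor's formula, $\|\Psi-\mu_h*\Psi\|_{L^1(I;L^2)}\le Ch^2[\p_s^2\Psi]_I$. Hence, for $s_*\le s\le s_*+\tau$,
\[
|||\cD[\chi_\tau\Psi^{y_0}](s)|||\le Ch^2[\p_s^2\Psi]_I+\text{negligible}.
\]
With $y_0=\delta$, $\Psi=\Phi-\Phi_0$ and Lemma~\ref{lemacross}, this proves \eqref{ext2}.

Now let $s_1$ be $s_*$ or $s_*+\tau$. We have shown that $\sup_{s\le s_1}|||\cD\Phi^{y_0}(s)|||\le\mathsf e$, uniformly in $y_0$, where $\mathsf e$ is negligible in the first case and $\mathsf e\preceq h^{5/2}$ in the second. Set $\nu(y_0)=\sup_{s\le s_1}\|z(s)\|_{L^2(|y|\ge y_0)}$. By Lemma~\ref{lemN}, $|\Phi|\le C\ell\delta|z|$ for $|y|\ge y_0$, up to a negligible term. Since $\cD$ has norm at most $\gamma^{-1}$ on $L^\infty_sL^2_y$,
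\[
\nu(y_0+\delta^2)\le\mathsf e+C\delta\,\nu(y_0)+\text{negligible}.
\]
We iterate this inequality from $y_0=\delta/4$ to $y_0=\delta/2$. The number of steps tends to infinity with $\ell$, so $\nu(\delta/2)\le2\mathsf e+\text{negligible}$.
\end{proof}

\begin{lemma}[Leading wave]\label{lemlead}
If $A$ is large enough, then $|\cD[\chi_\tau\Phi_0](s_*+\tau,y)|\ge c\,\ell^{-20}\tau^{11/2}$ for $4p\le y\le5p$ and large $n$.
\end{lemma}

\begin{proof}
We move the origin to $(s_*,y_*)$, and let $\chi_h=\chi(s'/h)\chi(y'/h)$. By \eqref{fep} and \eqref{nondeg} for $V_0$, the function $(\chi_\tau-\chi_h)\Phi_0$ satisfies Lemma~\ref{lemnsp}(ii). The proof of that lemma shows that its contribution is negligible, pointwise in $y$. Since $\ep$ is negligible, we are left with $\cD[\chi_hf(V_0)](\tau,y)$.

On the support of $\chi_h$, the phase in \eqref{Duh} differs from $\psi_0+k_1s'+k_2y'$ by a quantity $\preceq h^2\tau^{-3}=\tau^{4/5}$. Here $\psi_0$ is a constant and
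\[
k_1=\frac{y^2}{4\tau^2}+\ell^2,\qquad k_2=-\frac{y}{2\tau}.
\]
The amplitude is constant up to a relative error $\preceq h/\tau\le\tau^{4/5}$. Also $\|\chi_hf(V_0)\|_{L^1}\preceq h^3$. Therefore
\[
|\cD[\chi_hf(V_0)](\tau,y)|\ge c\,\tau^{-1/2}\Big|\iint e^{i(k_1s'+k_2y')}\chi_hf(V_0)\,ds'dy'\Big|-\mathsf e',\qquad
\mathsf e'\preceq\tau^{-1/2}\tau^{4/5}h^3=\tau^6 .
\]
For $j\ge4$ we have $\|\p_{s'}^j((1-\chi_h)f(V_0))\|_{L^1(\R^2)}\le Ch^{-j}$, and $hk_1\ge\tau^{-1/10}$. Up to a negligible error, the last integral is therefore the Fourier transform of the tempered distribution $f\circ V_0$ at the point $-k=-(k_1,k_2)$.

On $\mathbb C\simeq\R^2$ we have $\p_zf=\ln|z|^2+1$, so $\p_{\bar z}\p_z^2f$ is $\pi$ times the Dirac mass. Hence $|\hat f(k)|=8\pi|k|^{-3}$ for $k\ne0$. The linear map $V_0$ has norm $O(\ell)$, and its inverse has norm $O(1)$. It follows that
\[
|\widehat{f\circ V_0}(-k)|\ge c\,\ell^{-2}|k|^{-3}\ge c\,\ell^{-20}\tau^6 .
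\]
For large $A$, the resulting term $c\,\ell^{-20}\tau^{11/2}$ dominates $\mathsf e'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propem}]
Let $w=\alpha(s)\chi(e^{-\ell}y)z$ and $\tilde u=G+w$, for $-\delta/2\le s\le s_*+\tau$. By \eqref{model}, the residual $\mathcal R=i\tilde u_t+\tilde u_{xx}+f(\tilde u)$ equals
\[
f(G+w)-\sum_jf(G_j)+\alpha\chi(e^{-\ell}y)(\ell^2z-\Phi),
\]
up to a commutator whose $L^2$ norm is $|\alpha|$ times a negligible quantity.

For $|y|\le\delta/2$ we have $\zeta=1$, and the Gaussons other than $G_\pm$ are $O(e^{-4\ell^2})$. Since $\ln|\alpha|^2=-\ell^2+m$, the definition of $\cN$ gives
\[
f(G_++G_-+\alpha z)-f(G_+)-f(G_-)=\alpha(\Phi-\ell^2z)+O(\ep|\alpha|).
\]
So $\mathcal R/\alpha$ is negligible in this region.

For $|y|\ge\delta/2$, \eqref{f1} and \eqref{Gpm} give $|f(G_++G_-)-f(G_+)-f(G_-)|\le C|\alpha|e^{-\ell|y|/4}$. The other pairs contribute $O(e^{-(1+c)\ell^2/2})$ to the $L^2$ norm of $f(G)-\sum_jf(G_j)$. By \eqref{f2},
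\[
|f(G+w)-f(G)|\le C\ell^2\big(|w|+e^{-\ell^2}\mathbf 1_{|y|\le e^\ell}\big).
\]
Using Lemma~\ref{lemN} for $\Phi$, we obtain altogether
\[
\|\mathcal R(s)\|\le C\alpha_*\big(\ell^2\|z(s)\|_{L^2(|y|\ge\delta/2)}+\text{negligible}\big).
\]

At $s=-\delta/2$, \eqref{L2} and \eqref{zb} give $\|U-\tilde u\|\le C\ell^2e^{-\ell^2/2-\gamma\delta/2}$. This is $\alpha_*$ times a negligible quantity, because $|s_*|\ll\delta$. By \eqref{stab} and Lemma~\ref{lemext},
\[
\alpha_*^{-1}\|(U-\tilde u)(t_*)\|\ \text{ is negligible},\qquad\alpha_*^{-1}\|(U-\tilde u)(t_*+\tau)\|\preceq\tau h^{5/2}=\tau^{23/4}.
\]
At these two times $\|G\|_{L^2(x\ge p)}\le e^{-c\ell^6}$, so the first claim follows from Lemma~\ref{lemext}. For the second one, we use \eqref{ext2} and Lemma~\ref{lemlead}. The main term is at least $c\,\ell^{-20}\tau^{11/2}$, and the errors are $\preceq h^3+\tau^{23/4}\le2\tau^{57/10}$. The exponent of $\ell$ hidden in $\preceq$ does not depend on $A$, so the claim holds for $A$ large.
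\end{proof}

\subsection{Escape of fast waves}
The pressure of the focusing LogSE is negative and linear in the density, so it acts on small waves as much as on large ones. The usual monotonicity of the localized momentum \cite{MMT} must therefore be modified. We use a weight which slows down at a suitable rate.

\begin{lemma}\label{lemesc}
Let $p$ be large, $\sigma\ge p^2$, and let $T_0<T_1<T_2=T_1+\sigma^{-1}\le T_3$ satisfy $T_1-T_0\le e^\sigma$ and $T_3-T_1\le e^\sigma$. Then
\[
\|U(T_2)\|^2_{L^2(x\ge3p)}\le C\sigma\Big(\|U(T_1)\|^2_{L^2(x\ge p)}+\sum_{k\in\{0,3\}}\|U(T_k)\|_{L^2(x\ge\sigma|T_k-T_1|/2)}+2^{-p}\Big),
\]
where $C$ depends only on $\sup_t\|U(t)\|_{H^1}$.
\end{lemma}

\begin{proof}
Let $\phi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set $b=\phi^p$ and $B(y)=\int_1^yy'b'(y')dy'$, so that $b\le B\le2b$. Distinguishing the cases $\phi\ge\frac12$ and $\phi\le\frac12$, we find an absolute constant $C_0$ such that
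\begin{equation}\label{wt}
2b'+p^{-2}|b'''|\le C_0p\,(b+2^{-p}).
\end{equation}
Let $Y$ solve $Y''=-C_0p/Y$ with $Y(0)=p$ and $Y'(0)=\sigma$. Then $Y'^2=\sigma^2-2C_0p\ln(Y/p)$, and hence $\sigma/2\le Y'\le\sigma$ on $[0,e^\sigma]$. Put
\[
X(t)=Y(|t-T_1|),\qquad y=\frac{x}{X(t)},\qquad\nabla_XU=U_x-\frac i2\dot XyU .
\]
We have $X\ge p$ and $\int_{T_0}^{T_3}dt/X\le C$.

With $j=\im(\bar UU_x)$, the local conservation laws read
\begin{equation}\label{loc}
\p_t|U|^2+2j_x=0,\qquad j_t+\p_x\big(2|U_x|^2-|U|^2-\tfrac12\p_{xx}|U|^2\big)=0 .
\end{equation}
Define $\mathcal P(t)=\int\big(2b(y)j-\dot XB(y)|U|^2\big)dx$. For $t\ne T_1$, \eqref{loc} and \eqref{wt} give
\[
\dot{\mathcal P}=\frac4X\int b'|\nabla_XU|^2-\int\Big(\frac{2b'}X+\frac{b'''}{X^3}+\ddot XB\Big)|U|^2
\ge\frac4X\int b'|\nabla_XU|^2-\frac{Cp2^{-p}}X .
\]
At $T_1$, the function $\mathcal P$ has the jump $-2\sigma\int B|U(T_1)|^2$. Moreover $|\mathcal P(t)|\le C\sigma\|U(t)\|_{L^2(x\ge X(t))}$. Therefore
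\[
\mathcal K:=\int_{T_1}^{T_2}\frac1X\int b'|\nabla_XU|^2dx\,dt
\]
is bounded by the right-hand side in the statement.

Finally, \eqref{loc} gives $\frac d{dt}\|bU\|^2=\frac4X\int bb'\im(\bar U\nabla_XU)$. Since $b'\le Cp\le CX$ and $T_2-T_1\le1$, we infer $\|bU(T_2)\|\le\|bU(T_1)\|+C\mathcal K^{1/2}$. As $2X(T_2)\le3p$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By reflection, it suffices to treat the sign $+$. Fix $A\ge A_0$ with $4/A<\kappa$. For large $K$ we can choose $n$ such that $\sigma:=\ell^A$ lies in $[K^2,2K^2]$, because $t_{n+1}/t_n\to1$. Let $t_*/2\le t\le e^{2K}$. We apply Lemma~\ref{lemesc} with $p=\ell^3$, $T_0=2t_*$, $T_1=t_*$ and $T_3=t$.

By Proposition~\ref{propem}, the left-hand side is at least $\alpha_*^2\tau^{12}$, and the term at $T_1$ is $\alpha_*^2$ times a negligible quantity. By \eqref{L2}, the term at $T_0$ is at most $C\sigma e^{-2\ell^2+O(\ell)}$. Since $\alpha_*^2=e^{-\ell^2+o(\ell)}$, these two terms and $C\sigma2^{-p}$ are absorbed by the left-hand side. As $t-t_*\ge(1+|t|)/2$, we obtain
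\[
\|U(t)\|_{L^2(x\ge K^2(1+|t|)/4)}\ge e^{-2\ell^2}\ge\exp(-CK^{4/A}).
\]
The symmetries used in \eqref{Gpm} shift $t$ by a constant, shift $x$ by $O(1+|t|)$, and multiply $|U|$ by a constant. Undoing them gives the theorem for large $K$.
\end{proof}

\section{Long time dynamics near a sum of Gaussons}\label{sec:long}
Theorem~\ref{thm2} excludes convergence to a sum of Gaussons at any algebraic rate. We now show that convergence with no rate implies an algebraic rate on average. The reason is that the energy stored in the remainder must be taken from the Gaussons, which makes their phases and positions drift. We use modulation theory as in \cite{We,MMT}.

\begin{proposition}\label{proprate}
If \eqref{out} holds, then $\int_2^T\|U(t)\|^2_{L^2(x\ge t\ln t)}dt\le C\sqrt T$ for all $T\ge2$.
\end{proposition}

\begin{proof}
In this proof $\og_j,v_j,x_j,\theta_j$ are the parameters of $G_j^+$, and $m_j=M(G_j^+)$. The time $t$ is large, and $o(\cdot)$ refers to $t\to+\infty$. By \eqref{out}, $M(U)=\sum_jm_j$.

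\smallskip
\emph{Step 1: modulation.} Let $\xi_j=x-x_j-2v_jt-r_j$ and
\[
\Gamma_j=G_j^+(t,x-r_j)\exp\big(\tfrac12a_j+ib_j\xi_j+i(\phi_j+v_jr_j)\big),\qquad\Gamma=\sum_j\Gamma_j,\qquad w=U-\Gamma .
\]
By the implicit function theorem, there are real $C^1$ functions $a_j,b_j,r_j,\phi_j$ of $t$, tending to zero, such that
\begin{equation}\label{orth}
\int w\overline{\Gamma_j}=\int w\,\xi_j\overline{\Gamma_j}=0\quad\text{for all }j .
\end{equation}
We have $\|w\|\to0$, and hence $\|w\|_{L^\infty}\to0$ since $w$ is bounded in $H^1$. Set
\[
\cE=\int\big(|w_x|^2+\mathsf L|w|^2\big),\qquad\mathsf L=\ln\Big(2+\frac1{|\Gamma|^2+|w|^2}\Big),\qquad\mathsf d^2=\sum_j(a_j^2+b_j^2).
\]
A direct computation gives $i\p_t\Gamma_j+\p_{xx}\Gamma_j+f(\Gamma_j)=(\mathsf c_{j0}+\mathsf c_{j1}\xi_j)\Gamma_j$, with
\begin{equation}\label{cc}
\mathsf c_{j0}=\tfrac i2\dot a_j+a_j-\dot\phi_j+b_j(\dot r_j-b_j),\qquad\mathsf c_{j1}=i(\dot r_j-2b_j)-\dot b_j .
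\end{equation}
Let $|\mathsf c|=\sum_{j,k}|\mathsf c_{jk}|$. Write $U=\Gamma_j(1+\eta_j)$ and $\mathcal Q(\eta)=f(1+\eta)-2\re\eta$. With $\mathsf H_j=i\p_t+\p_{xx}+\ln|\Gamma_j|^2$, the equation becomes
\[
\mathsf H_j(\Gamma_j\eta_j)+\Gamma_j\big(2\re\eta_j+\mathcal Q(\eta_j)+\mathsf c_{j0}+\mathsf c_{j1}\xi_j\big)=0 .
\]
The operator $\mathsf H_j$ maps $\Gamma_j$ and $\xi_j\Gamma_j$ into their span, up to terms $O(|\mathsf c|)$ in $L^2$. Pairing the equation with these two functions and using \eqref{orth}, we get for $k=0,1$
\begin{equation}\label{mod}
2^{-k}M(\Gamma_j)\,\mathsf c_{jk}=-\int\xi_j^k\mathcal Q(\eta_j)|\Gamma_j|^2+o(|\mathsf c|)+O(e^{-ct^2}).
\end{equation}
We have
\begin{equation}\label{Q}
|\mathcal Q(\eta)|\le C\min(|\eta|^2,|\eta|^{3/2}),\qquad\re\mathcal Q(\eta)=|\eta|^2+O(|\eta|^3).
\end{equation}
When we bound the integral in \eqref{mod} by the first inequality, we may replace $\eta_j$ by $w/\Gamma_j$ and restrict to $|\xi_j|\le ct$, at the cost of an error $O(e^{-ct^2})$. In this region $|\Gamma|\le2|\Gamma_j|$, and therefore $(1+|\xi_j|)\min(1,|\Gamma_j/w|^{1/2})\le C\mathsf L$. It follows that
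\begin{equation}\label{cb}
|\mathsf c|\le C\cE+Ce^{-ct^2}.
\end{equation}

\smallskip
\emph{Step 2: an energy identity.} We expand $E+M$ at $\Gamma$. The linear term is $O(e^{-ct^2})$ by \eqref{orth}, because $-\p_{xx}\Gamma_j-f(\Gamma_j)$ lies in the span of $\Gamma_j$ and $\xi_j\Gamma_j$. By \eqref{ME} and \eqref{out},
\begin{equation}\label{enid}
0=\sum_jm_j\big((v_j^2-\og_j)a_j+2v_jb_j\big)+\int\big(|w_x|^2+F\big)+O(\mathsf d^2+e^{-ct^2}),
\end{equation}
where
\[
F=-|w|^2\ln|\Gamma|^2-|\Gamma|^2(\varsigma\ln\varsigma-\varsigma+1),\qquad\varsigma=|1+w/\Gamma|^2 .
\]
If $\varsigma=|1+\eta|^2$, then $\varsigma\ln\varsigma-\varsigma+1\le|\eta|^2(\ln(1+|\eta|^2)+C)$. Hence
\begin{equation}\label{Fb}
F\ge(\mathsf L-C)|w|^2 .
\end{equation}

The linear terms in \eqref{enid} are time derivatives, up to quadratic terms. Indeed, \eqref{cc}, \eqref{mod} and \eqref{cb} give
\[
m_ja_j=m_j\dot\phi_j-\int\re\mathcal Q(\eta_j)|\Gamma_j|^2+o(\cE)+O(\mathsf d^2+e^{-ct^2}).
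\]
Next, let $\varphi\in C_c^\infty(\R)$ satisfy $\varphi(y)=y$ for $|y|\le1$, and put
\[
y_j=\frac{x-x_j-2v_jt}{\sqrt t},\qquad Y_j=\sqrt t\int\varphi(y_j)|U|^2 .
\]
By \eqref{loc} and \eqref{orth},
\[
2m_jb_j=\dot Y_j-2\int\varphi'(y_j)\big(\im(\bar ww_x)-v_j|w|^2\big)+O(\mathsf d^2+t^{-1/2}).
\]
Set $\mathcal I=\sum_j\big(m_j(v_j^2-\og_j)\phi_j+v_jY_j\big)$, so that $\mathcal I=O(\sqrt t)$. Then \eqref{enid} becomes
\begin{equation}\label{IB}
\dot{\mathcal I}+\cB=o(\cE)+O(\mathsf d^2+t^{-1/2}),
\end{equation}
where
\[
\cB=\int\Big(|w_x|^2+F-\sum_j\Big[(v_j^2-\og_j)\re\mathcal Q(\eta_j)|\Gamma_j|^2+2v_j\varphi'(y_j)\big(\im(\bar ww_x)-v_j|w|^2\big)\Big]\Big).
\]

\smallskip
\emph{Step 3: coercivity.} We claim that $\cB\ge c\,\cE-t^{-1}$ for large $t$. Call the sets $\{|\xi_j|\le R\}$ the cores. If $R\ge R_0$ and $t$ is large, then $\mathsf L$ is large outside the cores. By \eqref{Q} and \eqref{Fb}, the integrand of $\cB$ is at least $\frac12(|w_x|^2+\mathsf L|w|^2)$ there, up to terms with integral $O(e^{-ct^2})$. In particular,
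\begin{equation}\label{co}
\cB\ge\tfrac12\cE-C\sum_j\int_{|\xi_j|\le R_0}|w|^2-Ce^{-ct^2}.
\end{equation}
Let $w_j=w\,\overline{\Gamma_j}/|\Gamma_j|$, viewed as a function of $\xi=\xi_j$. For fixed $R$, Taylor's formula and \eqref{Q} show that the $j$-th core contributes to $\cB$ the amount
\[
\mathsf q_R(w_j)+o(\cE)+O(e^{-ct^2}),\qquad\mathsf q_R(\mathsf h)=\int_{-R}^R\big(|\mathsf h'|^2+(\xi^2-1)|\mathsf h|^2-2(\re\mathsf h)^2\big)d\xi .
\]

If the claim fails, there is a sequence of times $t\to+\infty$ along which $\cB\le o(\cE)-t^{-1}$. By \eqref{co}, $\cE\ge c/t$ along this sequence, so the exponentially small errors are $o(\cE)$. Up to a subsequence, $w_j/\sqrt\cE$ converges to some $\mathsf h_j$, weakly in $L^2(\R)$ and in $H^1_{\rm loc}$, and strongly in $L^2_{\rm loc}$. We have $\mathsf h_j',\,\xi\mathsf h_j\in L^2$, and $\sum_j\mathsf q_R(\mathsf h_j)\le0$ for all $R\ge R_0$. By \eqref{orth}, $\mathsf h_j$ is orthogonal to $e^{-\xi^2/2}$ and $\xi e^{-\xi^2/2}$. On the orthogonal complement of these functions $-\p_\xi^2+\xi^2\ge5$, so $\mathsf q_\infty(\mathsf h_j)\ge2\|\mathsf h_j\|^2$. Thus every $\mathsf h_j$ vanishes. Then \eqref{co} gives $\cB\ge(\frac12-o(1))\cE$, a contradiction.

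\smallskip
\emph{Step 4: integration in time.} By \eqref{cc} and \eqref{cb}, the bounded function $\mathcal J=\sum_j(a_j\phi_j+\frac12b_jr_j)$ satisfies
\[
\dot{\mathcal J}=\mathsf d^2+o(\mathsf d^2+\cE)+O(e^{-ct^2}).
\]
Combining this with \eqref{IB} and Step~3, we obtain, for a large constant $C_2$ and all large $t$,
\[
\frac d{dt}\big(C_2\mathcal J-\mathcal I\big)\ge c\,(\cE+\mathsf d^2)-Ct^{-1/2}.
\]
Hence $\int^T\cE\,dt\le C\sqrt T$. Since $\|w\|^2\le C\cE$ and $\|\Gamma\|_{L^2(x\ge t\ln t)}\le Ce^{-t}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By \eqref{intro} with $\kappa=\frac12$, we have $\|U(t)\|^2_{L^2(x\ge t\ln t)}\ge t^{-1/4}$ for all large $t$. If \eqref{out} held, this would contradict Proposition~\ref{proprate}.
\end{proof}

\section{Conclusion}
We have shown that, for the focusing LogSE on the line, two Gaussons with different amplitudes never collide elastically, and that the same is true for generic families of $N$ Gaussons. The incoming solution does not converge to any sum of Gaussons in the energy space. It sends mass beyond every ray $|x|=Kt$, in an amount larger than any negative power of $t$. In this respect the LogSE differs from the cubic Schr\"odinger equation at all speeds, including the high speeds at which the two look alike in simulations. The waves used in the proof are far too small to be those seen in \cite{BCST}. The size of the total radiation, the case of equal amplitudes, and collisions with a nonzero impact parameter remain open.

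\end{document}
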